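\documentclass[a4paper, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}


\title[Sets avoiding distances close to 1 in normed spaces]{A nearly
  exponential bound for sets avoiding distances close to~1 in every
  normed space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{52C10, 52A21, 46B07, 05C15}

\begin{document}

\begin{abstract}
  We show that, in every $n$-dimensional normed space, a measurable set
  avoiding all distances between~1 and~$1 + \exp(-n^\kappa)$ has density
  at most~$\exp(-n^{1-\delta})$; here~$\delta > 0$ is arbitrary,
  $\kappa > 0$ depends only on~$\delta$, and~$n$ is large. For strongly
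  convex analytic norms, with constants so generous that every norm is
  within a factor~$1 + \exp(-n^\kappa/4)$ of such a norm, the same bound
  holds for sets avoiding the single distance~1.
\end{abstract}

\maketitle

Bachoc and Robins conjectured~\cite[Conjecture~1]{BachocBMP2019} that,
if the unit ball of a norm tiles~$\R^n$ by translations, then a
measurable set with no two points at distance~1 in this norm has upper
density\footnote{By the \textit{upper density} of~$A \subseteq \R^n$ we
  mean the limit superior, as~$R \to \infty$, of the proportion of the
  cube~$[-R, R]^n$ that lies in~$A$.} at most~$(1/2)^n$. The same bound
for the Euclidean norm was proposed by Moser, Larman, and
Rogers~\cite{LarmanR1972}, and Davies~\cite{Davies2026} has recently
obtained~$(1/2 + o(1))^n$ in this case. Behind both conjectures lies the
question of whether exponential decay occurs in \emph{every} norm, also
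when there is no symmetry or lattice structure to exploit.

Our main result is that nearly exponential decay does occur in every
norm, as soon as distance~1 is replaced by an extremely short interval.

\begin{theorem}\label{thm:shell}
  For every~$\delta > 0$ there is~$\kappa > 0$ such that the following
  holds for all large~$n$ and every norm on~$\R^n$. Each measurable set
  of upper density greater than~$\exp(-n^{1-\delta})$ contains
  points~$x$, $y$ with
  \[
    1 \leq \|x - y\| \leq 1 + \exp(-n^\kappa).
  \]
\end{theorem}

The power of~$n$ cannot exceed~1: open balls of radius~$1/2$ around the
points of a maximal $3$-separated set avoid all distances in~$[1, 2]$
and have density at least~$6^{-n}$. Applied to the closures of the color
classes, the theorem also shows that every coloring of~$\R^n$,
measurable or not, with fewer than~$\exp(n^{1-\delta})$ colors has a
monochromatic pair whose distance differs from~1 by less
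than~$2\exp(-n^\kappa)$.

A very small amount of curvature and smoothness makes the interval
unnecessary. Call a norm \textit{$r$-regular} if there are a Euclidean
norm~$|\cdot|$ with
\begin{equation}\label{eq:john}
  |x| \leq \|x\| \leq n |x| \qquad\text{for all~$x \in \R^n$}
\end{equation}
and a function~$g\colon \R^n \to \R$ with the following properties. The
unit ball is~$\{g \leq 1\}$; we have $\nabla^2 g \succeq rI$ on~$\R^n$
and~$|\nabla g(z)| \leq 1/r$ for~$|z| \leq 2$; and~$g$ extends
holomorphically to the tube~$|\operatorname{Im} z| \leq r$, where
$|\partial_u^3 g| \leq 1/r$ for every real~$u$ with~$|u| = 1$.

\begin{theorem}\label{thm:exact}
  For every~$\delta > 0$ there is~$\kappa > 0$ such that the following
  holds for all large~$n$. In every $\exp(-n^\kappa)$-regular norm
  on~$\R^n$, a measurable set avoiding distance~1 has upper density at
  most~$\exp(-n^{1-\delta})$. Moreover, every norm on~$\R^n$ is within a
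  factor~$1 + \exp(-n^\kappa/4)$ of such a norm.
\end{theorem}

These results fall short of the conjectures in two ways: the exponent
is~$n^{1-\delta}$ and not linear in~$n$, and for norms that are not
regular, polytopal norms among them, we need an interval of distances.

The plan is to show that a dense set contains a very long sequence of
points that is almost an arithmetic progression. This is enough, by the
following lemma.

\begin{lemma}\label{lem:crossing}
  Let~$x_0$, \dots,~$x_{N-1}$ and~$w$ be vectors in a normed space, and
  write~$\omega = \|w\|$ and~$e_i = \|x_i - x_{i-1} - w\|$.
  If~$N\omega \geq 4$, $\omega \leq 1/10$, and~$\sum_i e_i \leq 1/10$,
  then~$1 \leq \|x_j - x_i\| \leq 1 + 2\omega$ for some~$i < j$.
\end{lemma}

\begin{proof}
  Suppose not. Note that~$\|x_j - x_i\|$ is within~$1/10$
  of~$(j - i)\omega$. So for each integer~$i \in [0, 1/\omega]$ there is
  a least index~$j(i) > i$ with~$\|x_{j(i)} - x_i\| \geq 1$, and this
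  distance is in fact greater than~$1 + 2\omega$.

  Fix a value~$j$ of this function and let~$i_1$ and~$i_2$ be the
  smallest and the largest~$i$ with~$j(i) = j$. Let~$\nu$ be a linear
  functional of norm~1 with $\nu(x_j - x_{i_2}) = \|x_j - x_{i_2}\|$.
  Then~$(j - i_2)\nu(w) \geq 9/10$, while~$(j - i_2)\omega \leq 12/10$
  by the minimality of~$j$. Hence~$\nu(w) \geq \omega/2$ and
  \[
    1 + \omega + e_j > \|x_j - x_{i_1}\| \geq \nu(x_j - x_{i_1})
    \geq 1 + 2\omega + \frac{(i_2 - i_1)\omega}{2}
    - \sum_{i_1 < i \leq i_2} e_i.
  \]
  This gives
  $(i_2 - i_1 + 1)\omega \leq 2e_j + 2\sum_{i_1 < i \leq i_2} e_i$. The
  intervals~$[i_1, i_2]$ cover the integers in~$[0, 1/\omega]$, and in a
  minimal subcover no integer is covered more than twice. Summing over
  such a subcover we get~$1 \leq 6\sum_i e_i$, a contradiction.
\end{proof}

From now on fix an integer~$T \geq \max\{5, 4/\delta\}$ and write
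\[
  \theta = 1/T, \qquad \kappa = \theta / (20 \cdot 3^T), \qquad
  \eta = \exp(-n^\kappa).
\]
We assume that~$n$ is large in terms of~$T$, and~$C$ denotes absolute
constants. Fix a Euclidean norm satisfying~\eqref{eq:john}; John's
theorem provides one, even with~$\sqrt{n}$ in place of~$n$. For a
subspace~$E$ let~$P_E$ be the orthogonal projection onto~$E$, let~$G_E$
be a standard Gaussian vector in~$E$ with law~$\gamma_E$, and
set~$\ell(E) = \Ex\|G_E\|$. By Jensen's inequality, the expected norm of
a centered Gaussian vector increases with its covariance matrix.

The progression will follow a particle whose velocity lies in a
subspace~$E$ and which is kept close to our set by the
force~$P_E \nabla \log\rho$, where~$\rho$ is a smoothed version of the
set. Entropy shows that this force is small in the Euclidean norm. The
next lemma finds many subspaces for which it is then small in the given
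norm as well.

\begin{lemma}\label{lem:subspaces}
  There are a subspace~$Y$ with~$\dim Y \geq n/2$, a number~$b > 0$, and
  pairwise orthogonal subspaces~$E_1$, \dots,~$E_q$ of~$Y$ of the same
  dimension~$k$, with~$qk \geq n^{1-\theta}$, such that each~$E$ among
  them satisfies~$b/2 \leq \ell(E) \leq b$ and has the following
  property. Let~$\rho$ be a smooth positive probability density on a
  torus~$Y/\Lambda$ with~$\nabla^2 \log\rho \succeq -I$, and
  write~$s = P_E \nabla\log\rho$ and~$H = P_E (\nabla^2 \log\rho) P_E$.
  Then
  \begin{equation}\label{eq:property}
    \int (|s|^2 + \tr H^2)\,\rho \leq k n^{-2\theta}
    \qquad\text{implies}\qquad
    \int \|s\|\,\rho \leq \frac{n^{-4\kappa} b^2}{\ell(Y)}.
  \end{equation}
\end{lemma}

\begin{proof}
  For~$0 \leq i \leq T$ let~$k_i = \lceil n^{1 - i\theta} \rceil$, and
  let~$\varphi_i$ be the maximum of~$\ell(E)$ over all
  subspaces~$E \subseteq Y$ with~$\dim E \leq k_i$. Whatever the nonzero
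  subspace~$Y$ is, \eqref{eq:john}
  gives~$1/2 \leq \varphi_i \leq n^{3/2}$.

  Start with~$Y = \R^n$. For each~$i \geq 1$ take a maximal family of
  pairwise orthogonal $k_i$-dimensional subspaces~$E \subseteq Y$
  with~$\ell(E) \geq \varphi_i/2$. If one of these families has total
  dimension less than~$n^{1-\theta}$, replace~$Y$ by the orthogonal
  complement of this family in~$Y$ and repeat. By maximality, such a
  step at least halves one of the~$\varphi_i$, and it increases none. So
  the process stops after at most~$T \log_2(2n^{3/2})$ steps,
  and~$\dim Y \geq n/2 \geq k_1$ throughout. For~$i = 0$ take the
  family~$\{Y\}$. Now all families have total dimension at
  least~$n^{1-\theta}$.

  Write~$\varphi_i = n^{-a_i}\ell(Y)$, so~$a_0 = 0$. Let~$i$ be the
  first index with~$a_{i+1} \geq 3a_i + 10\kappa$, and~$i = T$ if there
  is none. Then~$a_i + 5\kappa \leq 5\kappa \cdot 3^i \leq \theta/4$. We
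  choose the $i$th family and~$b = \varphi_i$.
  With~$\epsilon = n^{-2a_i - 10\kappa}$ we have
  \begin{equation}\label{eq:drop}
    n^{-\theta/2} \leq \epsilon, \qquad\text{and}\qquad
    \varphi_{i+1} \leq \epsilon b \quad\text{if~$i < T$.}
  \end{equation}
  It suffices to show that the hypothesis in~\eqref{eq:property}
  implies~$\int \|s\|\rho \leq 4\sqrt{\epsilon}\, b$, since the
  right-hand side equals~$4n^{-5\kappa}b^2/\ell(Y)$.

  If~$i = T$, then~$E$ is a line and
  $\int \|s\|\rho = \sqrt{\pi/2}\,\ell(E) \int |s|\rho \leq
  2bn^{-\theta}$, which is enough. So let~$i < T$. For~$\lambda > 0$
  consider the smooth convex function
  $h(y) = \Ex\|y + \lambda G_E\|$ on~$E$. It satisfies
  $\|y\| \leq h(y) \leq \lambda b + \nabla h(y) \cdot y$. Let~$M$ be the
  negative part of~$H$, so~$0 \preceq M \preceq I$. Integrating by parts
  on the torus and using~$\nabla^2 h \succeq 0$ we get
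  \[
    \int \|s\|\,\rho - \lambda b \leq \int \nabla h(s) \cdot \nabla\rho
    = -\int \tr(\nabla^2 h(s) H)\,\rho
    \leq \int \tr(\nabla^2 h(s) M)\,\rho.
  \]
  The norm is differentiable almost everywhere on~$E$, and its
  derivative~$\nu_y$ at~$y$ is a functional of norm~1. So for fixed~$y$
  and~$M$, Gaussian integration by parts gives
  \[
    \tr(\nabla^2 h(y) M)
    = \lambda^{-1} \Ex \nu_{y + \lambda G_E}(M G_E)
    \leq \lambda^{-1} \Ex\|M G_E\|.
  \]
  The eigenvectors of~$M$ with eigenvalue greater than~$n^{-\theta/2}$
  span a space of dimension at most~$n^\theta \tr H^2$. Splitting it
  into orthogonal pieces of dimension at most~$k_{i+1}$ shows that
  \[
    \Ex\|M G_E\| \leq
    \Bigl(1 + \frac{n^\theta \tr H^2}{k_{i+1}}\Bigr)\varphi_{i+1}
    + n^{-\theta/2} b.
  \]
  Since~$kn^{-\theta} \leq 2k_{i+1}$, the integral of this bound
  against~$\rho$ is at most~$4\epsilon b$ by~\eqref{eq:drop}.
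  Hence~$\int \|s\|\rho \leq \lambda b + 4\epsilon b/\lambda$, and we
  take~$\lambda = 2\sqrt{\epsilon}$.
\end{proof}

Identify~$Y$ with~$\R^m$ by means of an orthonormal basis and let
\[
  \Sigma = \{\, z \in Y : 1 \leq \|z\| \leq 1 + \eta \,\}.
\]
Both theorems follow from a lower bound on the number of pairs whose
difference lies in~$\Sigma$.

\begin{proposition}\label{prop:count}
  Let~$L \geq 1$ and give~$\T = \R^m / L\Z^m$ its Haar probability
  measure. Let~$B \subseteq \T$ have
  measure~$\alpha \geq \exp(-2n^{1-4\theta})$ and let~$f(z)$ be the
  measure of~$B \cap (B - z)$. Then, with respect to Lebesgue measure
  on~$Y$,
  \[
    \int_\Sigma f(z)\, dz \geq n^{-Cn}.
  \]
\end{proposition}

\begin{proof}
  We first smooth~$B$. Let~$\rho_t$ be the density
  of~$X + \sqrt{t}\,G_Y$ on~$\T$, where~$X$ is uniform on~$B$ and
  independent of~$G_Y$. For~$t > 0$ the
  function~$\log\rho_t(p) + |p|^2/(2t)$ on~$Y$ is the logarithm of a
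  Laplace transform, hence convex, so~$t\nabla^2\log\rho_t \succeq -I$.
  Write
  \[
    D(t) = \int \rho_t \log\rho_t, \quad
    I_1(t) = \int |\nabla\log\rho_t|^2 \rho_t, \quad
    I_2(t) = \int \tr\bigl((\nabla^2\log\rho_t)^2\bigr) \rho_t.
  \]
  Then~$0 \leq D \leq V$, where~$V = 2n^{1-4\theta}$, and the heat
  equation gives\footnote{The first identity is de Bruijn's and the
    second is the flat case of the Bakry--\'Emery identity; see
    Chapter~5 of Bakry, Gentil, and Ledoux~\cite{BakryGL2014}.}
  $D' = -I_1/2$ and~$I_1' = -I_2$. So~$I_1$ is decreasing
  and~$tI_1(t) \leq 2V$, and every interval~$[u, 2u]$ contains a~$t$
  with~$I_2(t) \leq I_1(u)/u$. For this~$t$,
  \begin{equation}\label{eq:energy}
    t I_1(t) + t^2 I_2(t) \leq 10V.
  \end{equation}

  Set
  \[
    J = \lceil 2n^\kappa \rceil, \qquad \beta = n^{-2\kappa}, \qquad
    \sigma = \beta/\ell(Y).
  \]
  For~$0 \leq j < J$ pick
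  $t_j \in [4^{-j}\sigma^2,\, 2 \cdot 4^{-j}\sigma^2]$
  satisfying~\eqref{eq:energy}, and let~$t_J = 0$. The subspaces of
  Lemma~\ref{lem:subspaces} are orthogonal, so one of them, call it~$E$,
  satisfies
  \[
    \sum_{j < J} \int \Bigl(t_j |P_E \nabla\log\rho_{t_j}|^2
    + t_j^2 \tr\bigl((P_E (\nabla^2\log\rho_{t_j}) P_E)^2\bigr)\Bigr)
    \rho_{t_j} \leq \frac{10VJ}{q} \leq kn^{-2\theta}.
  \]
  Applying~\eqref{eq:property} to~$p \mapsto \rho_{t_j}(\sqrt{t_j}\,p)$
  we get
  \begin{equation}\label{eq:force}
    \int \|P_E \nabla\log\rho_{t_j}\|\,\rho_{t_j}
    \leq \frac{\beta^2 b^2}{\sqrt{t_j}\,\ell(Y)} \leq 2^j \beta b^2
    \qquad\text{for~$0 \leq j < J$.}
  \end{equation}

  A \textit{state} is a pair~$(p, v) \in Y \times E$. Say that a random
  state is \textit{of type~$j$} if, after~$p$ is reduced
  modulo~$L\Z^m$, its law is~$\mu_j = \rho_{t_j} \otimes \gamma_E$.
  For~$j < J$ we use two operations on such states.

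  The \textit{flow} is given by~$\dot{p} = v$
  and~$\dot{v} = P_E \nabla\log\rho_{t_j}(p)$. The force is smooth and
  bounded, so the flow exists for all times. It preserves~$\mu_j$,
  because the vector field multiplied by the density of~$\mu_j$ has
  divergence zero.

  To define the \textit{refinement}, write a point of~$\T$ with
  density~$\rho_{t_j}$ as~$P + \xi$, where~$P$ has
  density~$\rho_{t_{j+1}}$ and~$\xi$ is an independent centered Gaussian
  vector in~$Y$ with covariance~$(t_j - t_{j+1})I$. Given~$(p, v)$,
  draw~$\xi$ from its conditional law given~$P + \xi = p$ in~$\T$, draw
  an independent~$G_E$, and pass to
  \[
    \bigl(p - \xi,\ \sqrt{1 - \beta^2}\, v + \beta G_E\bigr).
  \]
  If~$(p, v)$ is of type~$j$, then the new state is of type~$j + 1$ and
  the unconditional law of~$\xi$ is the original Gaussian law.

  Now build a binary tree of states. Let~$\tau_j = 2^{4-j}/b$ and let
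  the root~$(p_{0,0}, v_{0,0})$ be of type~0. For~$j < J$,
  $0 \leq i < 2^j$, and~$d \in \{0, 1\}$, obtain the
  child~$(p_{j+1, 2i+d}, v_{j+1, 2i+d})$ from~$(p_{j,i}, v_{j,i})$ by
  running the flow for time~$d\tau_{j+1}$ and then refining, with fresh
  randomness for every child. All states at level~$j$ are of type~$j$.
  In particular the~$N = 2^J$ points~$x_i = p_{J,i}$ are each uniformly
  distributed on~$B$ modulo~$L\Z^m$.

  A child~$(p', v')$ of~$(p, v)$ deviates from uniform motion by
  \[
    \Delta p = p' - p - d\tau_{j+1} v \qquad\text{and}\qquad
    \Delta v = v' - v.
  \]
  The state has type~$j$ at every moment of the flow. So
  by~\eqref{eq:force} the flow contributes at
  most~$\tau_{j+1} 2^j \beta b^2 = 8\beta b$ to~$\Ex\|\Delta v\|$ and at
  most~$8\beta b \tau_{j+1}$ to~$\Ex\|\Delta p\|$. The refinement
  contributes at most~$2\beta b$
  and~$\sqrt{t_j}\,\ell(Y) \leq 2^{1-j}\beta$, respectively. Hence
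  \begin{equation}\label{eq:step}
    \Ex\bigl(\|\Delta p\| + \tau_{j+1}\|\Delta v\|\bigr)
    \leq C 2^{-j}\beta.
  \end{equation}
  Define~$c_j\colon [0, \tau_0) \to Y$ by
  $c_j(u) = p_{j,i} + (u - i\tau_j)v_{j,i}$
  for~$i\tau_j \leq u < (i+1)\tau_j$. On the interval that belongs to a
  child, $c_{j+1} - c_j$ is affine with initial value~$\Delta p$ and
  slope~$\Delta v$. So the total variation of~$c_{j+1} - c_j$, jumps
  included, is at most twice the sum
  of~$\|\Delta p\| + \tau_{j+1}\|\Delta v\|$ over the~$2^{j+1}$
  children, and by~\eqref{eq:step} its expectation is at most~$C\beta$.
  Since~$x_i = c_J(i\tau_J)$, summing over~$j$ gives,
  with~$w = \tau_J v_{0,0}$,
  \begin{equation}\label{eq:variation}
    \Ex \sum_{i=1}^{N-1} \|x_i - x_{i-1} - w\| \leq CJ\beta
    \leq Cn^{-\kappa}.
  \end{equation}

  There is an absolute constant~$c > 0$ such
  that~$\|G_E\| \geq \ell(E)/2$ with probability at
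  least~$c$.\footnote{This follows from the Paley--Zygmund inequality
    and the bound $\Ex\|G\|^2 \leq C(\Ex\|G\|)^2$, valid for every
    centered Gaussian vector and every norm; see Corollary~3.2 in Ledoux
    and Talagrand~\cite{LedouxT1991}.}
  As~$N\|w\| = 16\|v_{0,0}\|/b$, Markov's inequality
  and~\eqref{eq:variation} show that with probability at least~$c/3$ we
  have~$4 \leq N\|w\| \leq 32/c$ and the sum in~\eqref{eq:variation} is
  at most~$1/10$. Then~$2\|w\| \leq \eta$ by the choice of~$J$, and
  Lemma~\ref{lem:crossing} provides~$i < i'$
  with~$x_{i'} - x_i \in \Sigma$. Moreover~$(i' - i)\|w\| \geq 9/10$,
  so~$i' - i \geq cN/64$. Hence~$x_i$ and~$x_{i'}$ have different
  ancestors at level~$l = \lceil \log_2(64/c) \rceil$, which is an
  absolute constant.

  It remains to turn existence into counting. Consider the~$2^l$ states
  of type~$l - 1$ whose refinements form level~$l$. Call such a
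  state~$(p, v)$ \textit{typical} if~$\rho_{t_{l-1}}(p) \geq e^{-n}$
  and~$|v|^2 \leq n\log n$; with probability~$1 - o(1)$ all of them are
  typical. The law of the refinement of a fixed typical state has, with
  respect to~$\mu_l$, density at most
  \[
    \frac{L^m (C/\sigma)^m}{\rho_{t_{l-1}}(p)} \cdot
    \beta^{-k} e^{|v|^2/2} \leq L^m n^{Cn}.
  \]
  Here the first factor comes from Bayes' rule, its numerator being a
  bound for the density of~$\xi$ on~$\T$; the second factor is the
  maximum ratio between the density of the new velocity and that
  of~$\gamma_E$; and we used~$n^{-2} \leq \sigma \leq 1$. The later
  operations take~$\mu_l$ to~$\mu_J$, so they preserve this bound.

  Thus, if~$x_i$ and~$x_{i'}$ have different ancestors at level~$l$,
  then conditionally on~$x_i$ and on a typical state above~$x_{i'}$, the
  point~$x_{i'}$ has density at most~$n^{Cn} 1_B/\alpha$ with respect to
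  Lebesgue measure on~$\T$. Averaging over~$x_i$, the probability that
  all~$2^l$ states are typical and~$x_{i'} - x_i \in \Sigma$ is at
  most~$n^{Cn}\alpha^{-2}\int_\Sigma f$. A union bound now gives
  \[
    c/4 \leq 4^J n^{Cn} \alpha^{-2} \int_\Sigma f(z)\, dz,
  \]
  and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shell}]
  Let~$A$, which we may take to be a Borel set, have upper
  density~$a > \exp(-n^{1-\delta})$. Let~$L \geq 32m/a$. By Fubini's
  theorem, some translate of~$A$ covers at least a proportion~$a/2$ of
  the cube~$[0, L]^m \subseteq Y$. This translate then contains a
  compact set~$B \subseteq [2, L-2]^m$ of volume at least~$aL^m/4$.
  View~$B$ as a subset of~$\T$; since~$4\theta \leq \delta$,
  Proposition~\ref{prop:count} applies. Because of the margin we left,
  $f(z) > 0$ and~$\|z\| \leq 2$ imply that~$z$ is the difference in~$Y$
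  of two points of~$B$, and so of two points of~$A$. As~$f$ does not
  vanish on~$\Sigma$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
  We prove the density bound for $r$-regular norms
  with~$r = \eta^{1/10}$; this gives the statement with~$\kappa/2$ in
  place of~$\kappa$. Use the Euclidean norm from the definition of
  regularity. Suppose~$A$ avoids distance~1 and has upper density
  greater than~$\exp(-n^{1-\delta})$, and take~$B$ and~$f$ as in the
  previous proof. Since~$B$ is compact, $f$ vanishes in a neighborhood
  of the unit sphere~$\{g = 1\}$ in~$Y$.

  We claim that for all~$\zeta \in Y$ and real~$\lambda \neq 0$,
  \begin{equation}\label{eq:decay}
    \Bigl|\int_Y e^{i(\lambda g(z) + \zeta \cdot z)} e^{-|z|^2}\,
    dz\Bigr| \leq (r^4 |\lambda|)^{-m/2}.
  \end{equation}
  We may assume~$\lambda > 0$. With
  $\psi_h(z) = g(z + h/2) - g(z - h/2)$, the square of the left-hand
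  side is at most
  \[
    \int_Y \Bigl|\int_Y e^{i\lambda\psi_h(z)} e^{-2 z \cdot z}\,
    dz\Bigr|\, dh.
  \]
  For~$u = h/|h|$ we have~$\partial_u \psi_h \geq r|h|$ on~$Y$
  and~$|\partial_u^2 \psi_h| \leq |h|/r$ in the tube. So Taylor's
  formula gives $\operatorname{Im}\psi_h(z + itu) \geq r|h|t/2$
  for~$0 \leq t \leq r^2$. Moving the contour from~$z$ to~$z + ir^2u$
  bounds the inner integral by~$C^m \exp(-\lambda r^3|h|/2)$. The
  integral of this over~$h$ is at most~$(Cm/(\lambda r^3))^m$, which
  proves~\eqref{eq:decay}.

  The Fourier coefficients of~$f$ are nonnegative and sum
  to~$f(0) \leq 1$. So by~\eqref{eq:decay} the image of the
  measure~$f(z)e^{-|z|^2}dz$ under~$g$ has Fourier transform bounded
  by~$\min\{\pi^{m/2}, (r^4|\lambda|)^{-m/2}\}$. By Fourier inversion it
  has a density~$F$ with~$d = \lfloor m/4 \rfloor$ continuous
  derivatives, and~$|F^{(d)}| \leq \pi^{m/2} r^{-4(d+1)}$. Now~$F$
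  vanishes near~1, and on~$\Sigma$ we have~$|z| \leq 2$
  and~$1 \leq g \leq 1 + \eta/r$. Taylor's formula at~1 therefore gives
  \[
    \int_\Sigma f(z)\, dz \leq e^4 \int_1^{1 + \eta/r} F(t)\, dt
    \leq e^4 \pi^{m/2} (\eta/r^5)^{d+1}
    \leq C^n \exp(-n^{1+\kappa}/16),
  \]
  contradicting Proposition~\ref{prop:count}.

  For the last assertion let~$r = \exp(-n^\kappa)$, with any
  fixed~$\kappa > 0$, and let~$s = r^{1/3}$. Given a norm, choose the
  Euclidean norm so that~$|x| \leq \|x\| \leq \sqrt{n}\,|x|$ and set
  \[
    g(z) = \Ex\|z + sG_{\R^n}\| + s|z|^2.
  \]
  This function is even and entire, $\nabla^2 g \succeq 2sI$,
  and~$|\nabla g(z)| \leq \sqrt{n} + 4s$ for~$|z| \leq 2$. Letting one
  derivative fall on the norm and two on the Gaussian kernel
  gives~$|\partial_u^3 g| \leq C\sqrt{n}/s^2 \leq 1/r$
  for~$|\operatorname{Im} z| \leq s$. Finally,
  $\|z\| \leq g(z) \leq \|z\| + sn + s|z|^2$, so the
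  body~$\{g \leq 1\}$ lies between the balls of radii~$1 - 2ns$ and~1.
  It is thus the unit ball of an $r$-regular norm within a
  factor~$1 + \exp(-n^\kappa/4)$ of the given one.
\end{proof}

Larman and Rogers~\cite{LarmanR1972} hoped to reach the Euclidean
bound~$(1/2)^n$ through a local inequality inside the unit ball, which
Oliveira and Vallentin~\cite{OliveiraV2019} showed to be false.
Exponential decay in the Euclidean norm goes back to Frankl and
Wilson~\cite{FranklW1981}, and the conjectured bound is known in the
plane by work of Ambrus, Csisz\'arik, Matolcsi, Varga, and
Zs\'amboki~\cite{AmbrusCMVZ2024}. Bachoc, Bellitto, Moustrou, and
P\^echer~\cite{BachocBMP2019} proved the conjecture of Bachoc and Robins
in the plane and for the Voronoi cells of the lattices~$A_n$ by means of
discrete subgraphs of the unit-distance graph. For general norms such
graphs are of little help, since Alon, Buci\'c, and
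Davies~\cite{AlonBD2026} showed that the unit-distance graph of a
typical norm can be colored with a number of colors linear in~$n$. By
Theorem~\ref{thm:shell}, this number becomes nearly exponential once an
error of order~$\exp(-n^\kappa)$ in the distance is allowed. Forbidden
intervals in arbitrary norms were studied before by
Kupavskii~\cite{Kupavskii2011}, whose exponential lower bound concerns
long intervals, and in the plane by Voronov~\cite{Voronov2023}.

Several of the tools above are borrowed. The measure-preserving flow is
the one behind Hamiltonian Monte Carlo~\cite{DuaneKPR1987}, and the
refinement of positions is a discrete form of Eldan's stochastic
localization~\cite{Eldan2013}. The Fourier expansion of~$f$ is used as
in Oliveira and Vallentin~\cite{OliveiraV2010}, and the idea of
exploiting the vanishing of its derivatives at the forbidden distance is
taken from Davies~\cite{Davies2026}.

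Removing the factor~$n^{-\delta}$ from the exponent would remove the
interval as well. Indeed, a closed periodic set~$A \subseteq \R^n$ that
avoids distance~1 also avoids some interval~$[1, 1 + \epsilon]$, and so
does~$A^N$ in the norm~$\max_i \|x_i\|$ on~$(\R^n)^N$. If
Theorem~\ref{thm:shell} held with~$e^{-cn}$ in place
of~$\exp(-n^{1-\delta})$, then taking~$N$ large would show that~$A$ has
density at most~$e^{-cn}$, in every norm and every dimension.

\end{document}
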